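\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Comp}{\mathbb C}
\newcommand{\Real}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
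\newcommand{\cT}{\mathcal T}

\title[Classification of purely infinite free products]{The classification of purely infinite reduced free products of nuclear C*-algebras with almost periodic states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simple purely infinite reduced free products of separable nuclear C*-algebras, taken with respect to almost periodic states, are classified by unital KK-equivalence together with the type III factor that they generate. In particular, the free Araki--Woods C*-algebra of a non-trivial almost periodic representation depends only on the group generated by the eigenvalues, and this group is a complete invariant.
\end{abstract}

\maketitle

\section{Introduction}

Separable nuclear simple purely infinite C*-algebras are classified by KK-theory (Kirchberg and Phillips; see \cite{Ro}). Outside the nuclear class, reduced free products of nuclear UCT algebras with respect to \emph{traces} have recently been classified, provided that two of the factors contain Haar unitaries (\cite{ELN}, which builds on work of Hirshberg--Phillips and of Shlyakhtenko and reports an independent proof by White and collaborators; see also \cite{Na}). With non-tracial states, the same construction gives basic examples of simple purely infinite C*-algebras which are not nuclear (\cite{DR}). As far as we know, their isomorphism problem has been open, even for the free Araki--Woods C*-algebras of \cite{Sh1}. We solve it for almost periodic states:

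\begin{Theorem}[Theorem \ref{main}]
Let $A$ and $B$ be reduced free products of at least two, and at most countably many, unital separable nuclear C*-algebras other than $\Comp$, with respect to almost periodic states. Suppose that $A$ and $B$ are simple and purely infinite. Then $A\cong B$ if and only if $M_A\cong M_B$ and there is a KK-equivalence from $A$ to $B$ which takes $[1_A]$ to $[1_B]$.
\end{Theorem}

Here $M_A$ is the weak closure of $A$ in the GNS representation of the free product state. A faithful state is called \emph{almost periodic} if its normal extension to the GNS closure is faithful and has a diagonalizable modular operator. Examples are faithful traces, faithful states of finite dimensional algebras, the KMS state of the gauge action on $\mathcal O_n$, and states given by an injective density matrix in a faithful irreducible representation. The UCT is not assumed.

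The invariant $M_A$ cannot be dropped, and it can often be computed:

\begin{Corollary}[Corollary \ref{AW}]
Let $U$ and $V$ be non-trivial almost periodic orthogonal representations of $\Real$ on separable real Hilbert spaces $H$ and $K$. The free Araki--Woods C*-algebras $\Gamma(H,U)$ and $\Gamma(K,V)$ are isomorphic if and only if the eigenvalues of the analytic generators of $U$ and $V$ generate the same subgroup of $\Real_+^*$.
\end{Corollary}

The strategy shares its use of stable uniqueness with the classification of KK-contractible C*-algebras by Elliott and Niu \cite{EN}. There, a map is split into a part which is large in measure and a small remainder. The remainder is removed by the stable uniqueness theorem of Lin and Dadarlat--Eilers (\cite{Li}, \cite{DE}), applied in a separable subalgebra of a sequence algebra, and KK-contractibility takes the place of the UCT. The stable uniqueness theorem requires nuclear maps but not nuclear algebras, so only the remainder has to be nuclear. We show that for free products it always is (Theorem \ref{structure}):
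\begin{quote}
If $(e_n)$ is a bounded sequence in $M_A$ which tends to $0$ in the strong* topology, then $a\mapsto(e_n^*ae_n)_n$ is a nuclear map from $A$ to $\ell^\infty(M_A)/c_0(M_A)$.
\end{quote}
The large part is described by $M_A$, and it is now $M_A$ which is KK-contractible, being properly infinite.

The displayed statement is a uniform version of the Akemann--Ostrand property (\cite{AO}; see \cite{Oz} for free products). We prove it by an entropy estimate in the continuous core, along a deformation of the kind introduced in \cite{IPP}. The estimate was suggested by results on sparse factors of i.i.d.\ processes (\cite{CHV}, \cite{Fr}). The lifting arguments of Section \ref{sec-lift} follow Schafhauser's method (\cite{Sc1}, \cite{Sc2}), which Bouwen and Gabe \cite{BG} adapted to nuclear purely infinite algebras. They use Szab\'o's form \cite{Sz} of the uniqueness theorem.

\section{The class $\cS$}

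For a C*-algebra $D$, put $D_\infty=\ell^\infty(D)/c_0(D)$, and let $\iota:D\to D_\infty$ be the constant embedding. Put $\cC=\mathrm C^*(\mathbb F_\infty)$ and
$$I_A=\ker(A\otimes_{\max}\cC\to A\otimes_{\min}\cC).$$
For a c.p.\ map $\sigma:A\to D$, write $\hat\sigma=\sigma\otimes\id:A\otimes_{\max}\cC\to D\otimes_{\max}\cC$, identify $D$ with $D\otimes1$, and put
$$\cN(\sigma)=\{e\in D:\ e^*\sigma(\cdot)e\text{ is nuclear}\}.$$

\begin{lem}\label{nuc}
Let $A$ be unital, separable and exact, and let $\sigma,\sigma':A\to D$ be c.p.
\begin{enumerate}
\item $\sigma$ is nuclear if and only if $\hat\sigma(I_A)=0$.
\item A bounded sequence of c.p.\ maps $\sigma_n:A\to D$ induces a nuclear map into $D_\infty$ if and only if $\|\hat\sigma_n(x)\|\to0$ for all $x\in I_A$.
\item $\cN(\sigma)$ is a closed right ideal. If $\sigma-\sigma'$ takes values in a C*-algebra $L\subseteq\cN(\sigma)\cap\cN(\sigma')$, then $\cN(\sigma)=\cN(\sigma')$.
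\end{enumerate}
\end{lem}

\begin{proof}
(1) By Corollary 3.8.8 of \cite{BO}, $\sigma$ is nuclear exactly when $\sigma\otimes\id$ kills $\ker(A\otimes_{\max}C\to A\otimes_{\min}C)$ for every $C$. It suffices to take $C$ unital and separable, hence a quotient of $\cC$. By exactness, $I_A$ then maps onto this kernel.

(2) As $\cC$ has the lifting property, the map $\ell^\infty(D)\otimes_{\max}\cC\to\ell^\infty(D\otimes_{\max}\cC)$ is isometric (\cite{Pi}). Applying this to tails shows that $D_\infty\otimes_{\max}\cC\to(D\otimes_{\max}\cC)_\infty$ is isometric. Now use (1).

(3) By (1), $e\in\cN(\sigma)$ exactly when $\hat\sigma(x)^{1/2}e=0$ for all positive $x\in I_A$. This defines a closed right ideal. Let $h$ run through an approximate unit of $L$. Then
$$\|\hat\sigma(x)^{1/2}e\|^2=\|e^*(1-h)\hat\sigma(x)(1-h)e\|,$$
the same holds for $\sigma'$, and the difference of the two right-hand sides tends to $0$.
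\end{proof}

Let $M$ be a von Neumann algebra with a faithful normal state $\varphi$, and write $\|x\|_\varphi=\varphi(x^*x)^{1/2}$. For a unital C*-subalgebra $B\subseteq M$, let $\cE_B\subseteq B_\infty$ consist of the sequences which converge strong* in $M$, and let $\cJ_B$ consist of those with limit $0$. Then $\cJ_B$ is hereditary in $B_\infty$. If $B$ is weakly dense, Kaplansky's theorem gives an extension
\begin{equation}\label{ext}
0\longrightarrow\cJ_B\longrightarrow\cE_B\xrightarrow{\ \lim\ }M\longrightarrow0.
\end{equation}
A quasicentral approximate unit and a diagonal sequence argument give the following.
\begin{itemize}
\item[$(*)$] For each separable C*-algebra $D\subseteq\cE_B$, there is a positive contraction $f\in\cJ_B$ which commutes with $D$ and acts as a unit on $D\cap\cJ_B$.
\end{itemize}

\begin{defn}
A c.p.\ map $\sigma:A\to M_\infty$ is \emph{admissible} if $\cJ_M\subseteq\cN(\sigma)$. Let $A$ be a unital, separable, exact and weakly dense C*-subalgebra of $M$. The pair $(A,M)$ is in the class $\cS$ if
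\begin{enumerate}
\item[(S1)] the inclusion $A\to M_\infty$ is admissible, and
\item[(S2)] there are u.c.p.\ maps $T_k:M\to A$ such that $T_k(a)\to a$ in norm for $a\in A$, and $T_k(x)\to x$ strong* for $x\in M$.
\end{enumerate}
\end{defn}

\begin{lem}\label{range}
Let $(B,M)\in\cS$, let $A$ be separable, and let $\sigma:A\to B_\infty$ be admissible. For $e\in\cJ_B$, the map $e^*\sigma(\cdot)e$ is nuclear as a map into $\cJ_B$.
\end{lem}

\begin{proof}
If $k(n)$ grows fast enough, the u.c.p.\ map $(T_{k(n)}):M_\infty\to B_\infty$ fixes the separable set $e^*\sigma(A)e$. So the map is nuclear into $B_\infty$. Compress by an approximate unit of the hereditary subalgebra $\cJ_B$.
\end{proof}

\begin{prop}\label{invariant}
If $(A,M),(B,M')\in\cS$, where $M$ and $M'$ are non-injective factors, and if $A\cong B$, then $M\cong M'$.
\end{prop}

\begin{proof}
Identify $A$ with $B$. If the two factor representations are not quasi-equivalent, they are disjoint. Then there are positive contractions $e_n\in A$ which tend strongly to $0$ in $M$ and to $1$ in $M'$. By Lemma \ref{range}, $a\mapsto(e_nae_n)$ is nuclear into $A_\infty$. Taking ultraweak limits in $M'$ along a free ultrafilter shows that the inclusion $A\to M'$ is nuclear. By (S2), $\id_{M'}$ is then a pointwise strong limit of nuclear u.c.p.\ maps. So $M'$ is injective, a contradiction.
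\end{proof}

\section{An entropy estimate}

\begin{defn}\label{triple}
A \emph{Gaussian triple} consists of von Neumann algebras $P\subseteq\tilde P\subseteq\hat P$ with a finite faithful normal trace $\tau$, and a continuous trace preserving action $(\alpha_\theta)$ of $\Real$ on $\hat P$ which fixes $P$, such that
\begin{enumerate}
\item $\Ex_{\tilde P}\alpha_\theta=(\cos\theta)^N$ on $L^2(\tilde P)$, where $N$ is self-adjoint with spectrum in $\{0,1,2,\dots\}$ and kernel $L^2(P)$, and
\item the action of $P\odot\tilde P^{\op}$ on $\cH=L^2(\hat P)\ominus L^2(\tilde P)$ is continuous for the minimal norm.
\end{enumerate}
\end{defn}

Fix a Gaussian triple, and write $\Ex=\Ex_P$ and $y_t=e^{-tN}y$. By (1), the maps $y\mapsto y_t$ on $\tilde P$ are u.c.p., trace preserving and $P$-bimodular, and $y_t\to\Ex y$ as $t\to\infty$. Let $\nabla y=\frac{d}{d\theta}\alpha_\theta(y)|_{\theta=0}$ for $y\in L^2(\tilde P)$. By (1), $\nabla$ is closed, has the same domain as $N^{1/2}$, takes values in $\cH$, and satisfies $\nabla^*\nabla=N$. It commutes with the adjoint, vanishes on $P$, and obeys the Leibniz rule on bounded elements.

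For $y\in\tilde P$ and $r\in[0,1]$, define $K_{y,r}X=ryX+(1-r)Xy$ on $\cH$. If $y$ is positive, invertible and in the domain of $\nabla$, then
$$\nabla\log y=\int_0^1K_{y,r}^{-1}\nabla y\,dr.$$
This is the chain rule (cf.\ \cite{CS}): approximate $\log$ in $C^1$ by polynomials, and use $\frac{\log s-\log s'}{s-s'}=\int_0^1\frac{dr}{rs+(1-r)s'}$.

For an $\cH$-valued function $X$ of $(t,r)\in(0,\infty)\times[0,1]$, put
$$Q_y(X)=\iint\langle K_{y_t,r}X,X\rangle\,dr\,dt.$$
This is linear in $y$. For positive invertible $y\in\tilde P$, put $X_y(t,r)=K_{y_t,r}^{-1}\nabla y_t$. Since $\frac d{dt}\tau(y_t\log y_t)=-\langle\nabla y_t,\nabla\log y_t\rangle$, one has
\begin{equation}\label{S}
S(y):=\tau(y\log y)-\tau(\Ex y\log\Ex y)=Q_y(X_y).
\end{equation}
Expanding the squares gives, for positive invertible $y$ and $z$,
\begin{equation}\label{defect}
Q_y(X_y-X_{y+z})+Q_z(X_z-X_{y+z})=S(y)+S(z)-S(y+z).
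\end{equation}
For unitaries $u\in P$ one has $X_{uyu^*}=uX_yu^*$. Each $X=X_y$ satisfies $X(t,r)^*=X(t,1-r)$, and for any $X$ with this symmetry,
\begin{equation}\label{right}
Q_y(X)=2\iint(1-r)\langle Xy_t,X\rangle\,dr\,dt.
\end{equation}

\begin{lem}\label{flat}
Let $F\subset P$ be a finite set of unitaries containing $1$, and let $\kappa,C,L\geq1$. Let $\xi\in\tilde P$ and $d=\xi\xi^*$. Suppose that $\tau(d)=1$, that the non-zero spectrum of $d$ lies in $[e^L,\kappa e^L]$, and that $\Ex d\leq Ce^{\sqrt L}$. Then, for all contractions $c_u\in\tilde P$,
$$\Big|\sum_{u\in F}\tau(u\xi c_u\xi^*)\Big|\leq\Big\|\sum_{u\in F}u\otimes c_u^{\op}\Big\|_{\min}+O(L^{-1/4}),$$
where the implied constant depends only on $|F|$, $\kappa$, $C$ and $\tau(1)$.
\end{lem}

\begin{proof}
Put $D=\sum_{u\in F}udu^*$. Let $0\leq y\leq D$ and $\lambda\in\{1,2\}$. The support of $y$ has trace at most $|F|e^{-L}$, and $\|y\|\leq|F|\kappa e^L$. For $s$ between $0$ and $|F|\kappa e^L$ one has $(s+\lambda)\log(s+\lambda)-Ls=O(e^L)$. Hence $\tau((y+\lambda)\log(y+\lambda))=L\tau(y)+O(1)$. Also $\Ex y\leq|F|Ce^{\sqrt L}$, and therefore
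$$S(y+\lambda)=L\tau(y)+O(\sqrt L).$$
Put $X=X_{D+2}$. Apply \eqref{defect} to $y+1$ and $D-y+1$. The terms linear in $L$ cancel, and so
\begin{equation}\label{robust}
Q_{y+1}(X_{y+1}-X)=O(\sqrt L).
\end{equation}
By \eqref{S} and the triangle inequality, $Q_{y+1}(X)=L\tau(y)+O(L^{3/4})$. Subtracting the case $y=0$ gives
\begin{equation}\label{mass}
Q_y(X)=L\tau(y)+O(L^{3/4}),\qquad0\leq y\leq D.
\end{equation}
For $y=udu^*$, \eqref{robust} reads $Q_{d+1}(X_{d+1}-u^*Xu)=O(\sqrt L)$. Comparing with the case $u=1$, one obtains $Q_d(X-u^*Xu)=O(\sqrt L)$. By \eqref{right},
\begin{equation}\label{central}
\iint(1-r)\|(uX-Xu)d_t^{1/2}\|_2^2\,dr\,dt=O(\sqrt L),\qquad u\in F.
\end{equation}

Define a functional on $P\odot\tilde P^{\op}$ by
$$\Omega(a\otimes c^{\op})=\frac2L\iint(1-r)\langle aX(\xi c\xi^*)_t,X\rangle\,dr\,dt.$$
The maps $c\mapsto(\xi c\xi^*)_t$ are c.p. So, by Definition \ref{triple}(2), $\Omega$ is positive and continuous for the minimal norm. By \eqref{mass}, its norm is $1+O(L^{-1/4})$.

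Let $u\in F$ and $\|c\|\leq1$. Then $(\xi c\xi^*)_t=d_t^{1/2}c'd_t^{1/2}$ for a contraction $c'$. By the Cauchy--Schwarz inequality, \eqref{mass} and \eqref{central}, replacing $uX$ by $Xu$ changes $\Omega(u\otimes c^{\op})$ by $O(L^{-1/4})$. Since $u(\xi c\xi^*)_t=(u\xi c\xi^*)_t$, the result of this replacement is $L^{-1}Q_{u\xi c\xi^*}(X)$. Finally,
$$u\xi c\xi^*=\sum_{k=0}^3i^ky_k,\qquad y_k=\tfrac14(u\xi c+i^k\xi)(u\xi c+i^k\xi)^*\leq D.$$
So \eqref{mass} gives $\Omega(u\otimes c^{\op})=\tau(u\xi c\xi^*)+O(L^{-1/4})$, and the lemma follows.
\end{proof}

\begin{prop}\label{small}
Let $a_1,\dots,a_k\in P$, $C\geq1$ and $\eps>0$. There is $\delta>0$ with the following property. If $\xi\in L^2(\tilde P)$, $\|\xi\|_2\leq1$, $\Ex(\xi\xi^*)\leq C$, and the support of $\xi$ has trace at most $\delta$, then for all contractions $c_j\in\tilde P$,
$$\Big|\sum_j\tau(a_j\xi c_j\xi^*)\Big|\leq\Big\|\sum_ja_j\otimes c_j^{\op}\Big\|_{\min}+\eps.$$
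\end{prop}

\begin{proof}
After rewriting the tensor and rescaling, one may assume that the $a_j$ form a finite set $F$ of unitaries containing $1$. Fix a large $\rho\geq3$ and a large integer $m$. Let $p_i$ be the spectral projection of $\xi^*\xi$ for $[\rho^i,\rho^{i+1})$. Discard the pieces $\xi p_i$ with $\rho^i<\delta^{-1/2}$, and those with $i$ in a suitable residue class modulo $m$. This changes $\xi$ by a vector of squared norm at most $\rho\delta^{1/2}+1/m$.

The remaining pieces group into blocks $\xi_1,\xi_2,\dots$. The non-zero spectrum of $\xi_j^*\xi_j$ lies in $[e^{L_j},\rho^me^{L_j}]$, where $L_1\geq\frac12\log(1/\delta)$ and $L_{j+1}\geq L_j+1$. The sum $\xi_{<j}=\xi_1+\dots+\xi_{j-1}$ satisfies $\|\xi_{<j}\|^2\leq e^{L_j}/\rho$. Put $m_j=\|\xi_j\|_2^2$. For a unitary $u$ and a contraction $c$,
$$|\tau(u\xi_jc\xi_{<j}^*)|,\ |\tau(u\xi_{<j}c\xi_j^*)|\leq\|\xi_j\|_1\|\xi_{<j}\|\leq m_j\rho^{-1/2}.$$
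So the cross terms contribute at most $2|F|\rho^{-1/2}$.

The diagonal terms with $m_j<e^{-\sqrt{L_j}}$ contribute at most $|F|\sum_je^{-\sqrt{L_j}}$, which tends to $0$ with $\delta$. For the other $j$, Lemma \ref{flat} applies to $m_j^{-1/2}\xi_j$ with $\kappa=\rho^m$ and $L=L_j-\log m_j\geq L_j$, because $\Ex(\xi_j\xi_j^*)\leq C$. Sum the resulting estimates with the weights $m_j$. Choosing first $\rho$ and $m$, and then $\delta$, proves the proposition.
\end{proof}

\section{Model deformations}\label{sec-model}

In this section, $M$ is an injective von Neumann algebra with separable predual, and $\varphi$ is a faithful normal almost periodic state. Let $M_0$ be the weakly dense $*$-algebra spanned by the eigenoperators of the modular group $\sigma^\varphi$. For $a\in M_0$, the functional $\varphi(a^*\cdot a)$ is dominated by a multiple of $\varphi$. Thus right multiplication by $a$ is bounded for $\|\cdot\|_\varphi$.

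Fix a countable group containing the modular eigenvalues. Let $W$ be a free Araki--Woods factor (\cite{Sh1}) with infinitely many generators
$$w=\ell(h)+\sqrt\lambda\,\ell(h')^*$$
for each $\lambda$ in this group. Here the $\ell(h)$ are the left creation operators of an orthonormal family, with a different pair $h,h'$ for each generator. Each $w$ is an eigenoperator. Those with $\lambda=1$ provide free semicircular elements in the centralizer. Denote the free product state of $M*W$ again by $\varphi$, and let $\Ex:M*W\to M$ be the expectation. In the free product representation, $\ell(h)^*x\ell(h')=\langle h',h\rangle\varphi(x)$ for $x\in M$.

Give $M_0\odot M_0$ the inner product $\langle a\otimes b,a'\otimes b'\rangle=\varphi(a^*a')b^*b'$. We shall use finite rank maps of the form
\begin{equation}\label{form}
x\mapsto\sum_l\langle\zeta_l,x\zeta_l\rangle,\qquad\zeta_l\in M_0\odot M_0\quad\text{(a finite sum)}.
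\end{equation}

\begin{lem}\label{semi}
There is a sequence of self-adjoint elements $s$ of the centralizer of $M*W$, each a finite sum of terms $awb$ and $aw^*b$ with $a,b\in M_0$, such that $\Ex(s^2)=1$ and the maps $\eta(x)=\Ex(sxs)$ converge to $\id_M$ pointwise strong*. Each $\eta$ is u.c.p., preserves $\varphi$, and has the form \eqref{form}.
\end{lem}

\begin{proof}
Injectivity gives normal u.c.p.\ maps $T$ which factor through matrix algebras and converge to $\id_M$ pointwise ultraweakly. After taking convex combinations, $T(x)\to x$ in $\|\cdot\|_\varphi$ and $\|\varphi\circ T-\varphi\|\to0$. Approximating the coefficients by elements of $M_0$, we may take $T$ of the form \eqref{form} (no longer unital) with the same two properties.

Replace each $\zeta_l$ by its homogeneous components for $\sigma^\varphi\otimes\sigma^\varphi$. This replaces $T$ by the mean of $\sigma_t^\varphi T\sigma_{-t}^\varphi$. It does not increase $\|\varphi\circ T-\varphi\|$, nor $\|T(x)-x\|_\varphi$ for an eigenoperator $x$.

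Write $\zeta_l=\sum_ka_{kl}\otimes b_{kl}$. Choose distinct generators $w_l$ whose eigenvalues are inverse to those of the $\zeta_l$. Then $z=\sum a_{kl}w_lb_{kl}$ is in the centralizer, $\Ex(z^*xz)=T(x)$ and $\Ex(zxz)=0$. Moreover $\varphi(T(x))=\varphi(x\Ex(zz^*))$. So $\Ex(z^*z)$ and $\Ex(zz^*)$ are close to $1$ in the $L^1$-norm of the centralizer of $M$. Put $s_0=(z+z^*)/\sqrt2$ and $k=\Ex(s_0^2)$. Then $\varphi(|k-1|)$ is small, and
$$\varphi(x^*s_0xs_0)=\mathrm{Re}\,\varphi(x^*T(x)).$$

Put $\eps=\varphi(|k-1|)^{1/2}$, $p=1_{[0,1+\eps]}(k)$ and $s_1=(1+\eps)^{-1/2}ps_0p$. Then $\Ex(s_1^2)\leq1$. Since $\varphi((1-p)k)\leq\eps+\eps^2$, the norm $\|s_1-s_0\|_\varphi$ is small. Put $b=(1-\Ex(s_1^2))^{1/2}$ and
$$s=s_1+\varphi(b^2)^{-1/2}bs'b,$$
where $s'$ is a new standard semicircular element of the centralizer of $W$. (Omit the last term if $b=0$.) Then $\Ex(s^2)=1$, and $\|s-s_0\|_\varphi$ is small.

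The map $\eta$ is u.c.p., has the form \eqref{form}, and satisfies $\varphi(\eta(x))=\varphi(xs^2)=\varphi(x)$. For an eigenoperator $x$ we have shown that $\varphi(x^*\eta(x))\to\|x\|_\varphi^2$ along the sequence. As $\eta$ is a contraction for $\|\cdot\|_\varphi$, the convergence follows.
\end{proof}

\begin{lem}\label{unitary}
There is a sequence of unitaries $U$ in the centralizer of $M*W$ such that the maps $x\mapsto\Ex(UxU^*)$ converge to $\id_M$ pointwise strong*, and each has the form
$$rR'+(1-r)\varphi(\cdot)1,$$
where $r<1$ and $R'$ is a normal, finite rank, $\varphi$-preserving u.c.p.\ map. The numbers $r\to1$ may be prescribed.
\end{lem}

\begin{proof}
With $s$ and $\eta$ as in Lemma \ref{semi}, one has $s=V+V^*$, where $V$ is a sum of terms $a\ell(h)b$ and $V^*xV=\eta(x)$. Thus $s$ is an $M$-valued semicircular element (\cite{Sh2}), and $V$ is an isometry. The Chebyshev polynomials satisfy $C_k(s)=\sum_{j=0}^kV^jV^{*(k-j)}$, and so
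$$\Ex(C_k(s)xC_l(s))=\delta_{kl}\eta^k(x).$$
Fix a continuous $f:[-2,2]\to\mathbb T$ of mean zero for the semicircle law, and expand $f=\sum_{k\geq1}f_kC_k$ in $L^2$. Then
$$R'(x):=\Ex(f(s)xf(s)^*)=\sum_{k\geq1}|f_k|^2\eta^k(x).$$
This map has its range inside that of $\eta$, and it tends to $\id_M$ along with $\eta$. Take $U=f(s)v$, where $v$ is a unitary function of a new semicircular element of the centralizer of $W$, with $|\varphi(v)|^2=r$.
\end{proof}

\begin{lem}\label{cpap}
Let $A\subseteq M$ be a unital, separable, nuclear and weakly dense C*-subalgebra. There are normal, finite rank, $\varphi$-preserving u.c.p.\ maps $M\to A$ which converge to the identity on $A$ in the point-norm topology.
\end{lem}

\begin{proof}
Consider the u.c.p.\ maps $\mu:M\to\mathrm M_n$, $\mu(x)=[\varphi(a_j^*xa_k)]$, where $a_1,\dots,a_n\in M_0$ are orthonormal. Each $\eta$ of Lemma \ref{semi} has the form $\nu'\mu$ with $\nu':\mathrm M_n\to M$ u.c.p. By nuclearity, and since the GNS representation is faithful, $\id_A$ is a point-norm limit of maps $\nu''\mu|_A$ with $\nu'':\mathrm M_n\to A$ u.c.p. Enlarging the family $(a_j)$, we may use the same $\mu$ in both.

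Write $M=zA^{**}$ with $z$ a central projection, and put $\nu=z\nu'+(1-z)\nu''$. Then $\nu\mu|_A$ approximates $\id_A$ pointwise weak* in $A^{**}$, and $\varphi\nu\mu=\varphi$. Approximate $\nu$ weak* by c.p.c.\ maps $\nu_1:\mathrm M_n\to A$. Since $\Tr\circ\mu$ is dominated by a multiple of $\varphi$, for any $\eps>0$ one eventually has $\varphi\nu_1\mu\leq(1+\eps)\varphi$.

So $\id_A$ is in the point-weak closure, hence in the point-norm closure, of the convex set of restrictions of normal finite rank c.p.c.\ maps $T:M\to A$ with $\varphi\circ T\leq\varphi$. If $T(1)\neq1$, add to $T$ the map
$$x\mapsto\frac{\varphi(x-T(x))}{\varphi(1-T(1))}(1-T(1)),$$
which is c.p.\ of norm $\|1-T(1)\|$.
\end{proof}

\section{Nuclearity of small compressions}

Let $(A,\varphi)=*_i(A_i,\varphi_i)$ be the reduced free product of at most countably many unital separable nuclear C*-algebras with almost periodic states. Let $M=*_iM_i$ be its weak closure. The $M_i$ are injective, and $A$ is exact (Corollary 4.8.3 of \cite{BO}).

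Normal state preserving u.c.p.\ maps $S_i$ on the $M_i$ have a normal free product $*_iS_i$ on $M$, which acts letter by letter on reduced words (\cite{BD}). The projection $P_k$ onto words of length $k\geq1$ is a normal map on $M$ of norm at most $4k$ (\cite{RX}). Suppose that all $S_i$ have finite rank, that $S_i=\varphi_i(\cdot)1$ for all but finitely many $i$, and that $r<1$. Then
\begin{equation}\label{series}
*_i\big(rS_i+(1-r)\varphi_i(\cdot)1\big)=\sum_{k\geq0}r^k(*_iS_i)P_k
\end{equation}
is a norm limit of normal finite rank maps. It takes values in $A$ if each $S_i$ takes values in $A_i$.

Let $W=*_iW_i$, with $W_i$ as in Section \ref{sec-model} for $M_i$, and put $\tilde M=M*W=*_i(M_i*W_i)$. Take unitaries $U_i\in M_i*W_i$ as in Lemma \ref{unitary}, with a common $r$. For all but finitely many $i$, take instead a Haar unitary of the centralizer of $W_i$. Then $\beta=*_i\Ad(U_i)$ is a state preserving automorphism of $\tilde M$, and
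\begin{equation}\label{R}
R=\Ex_M\circ\beta|_M=*_iR_i,\qquad R_i=\Ex_{M_i}(U_i\cdot U_i^*),
\end{equation}
has the form \eqref{series}. There is a sequence of such maps for which every $R_i$ tends to $\id_{M_i}$ pointwise strong*.

\begin{lem}\label{core}
For $R$ as in \eqref{R}, the map $R|_A:A\to M_\infty$ is admissible.
\end{lem}

\begin{proof}
Let $(e_n)\in\cJ_M$ be a sequence of contractions, and let $x\in I_A$ be positive. By Lemma \ref{nuc}, we must show that $\|e_n^*\hat R(x)e_n\|\to0$.

By Kirchberg's theorem (\cite{Ki}), the norm of $M\otimes_{\max}\cC$ is computed by the states which are normal on $M$. In terms of Haagerup's $L^p$-spaces (\cite{Te}), these states have the form $a\otimes z\mapsto\tr(a\xi\Phi(z)\xi^*)$, with $\xi\in L^2(M)$ a unit vector and $\Phi:\cC\to M^{\op}$ c.p.c. Now $x$ is a limit of algebraic tensors whose minimal norms tend to $0$. So it is enough to prove, for $a_1,\dots,a_k\in M$ and $\eps>0$, that for all large $n$
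\begin{equation}\label{goal}
\Big|\sum_j\tr\big(R(a_j)e_n\xi c_j\xi^*e_n^*\big)\Big|\leq\Big\|\sum_ja_j\otimes c_j^{\op}\Big\|_{\min}+\eps
\end{equation}
for all unit vectors $\xi\in L^2(M)$ and all contractions $c_j\in M$.

\emph{Step 1: a Gaussian triple.} Put $\hat M=M*W*W$. Let $\alpha_\theta$ fix $M$ and act on $W*W$ by second quantization of the rotation through $\theta$. It preserves the state, and $\Ex_{\tilde M}\alpha_\theta=(\cos\theta)^N$ on $L^2(\tilde M)$, where $N$ counts the total Fock degree in $W$. All of this extends to the cores $c(M)\subseteq c(\tilde M)\subseteq c(\hat M)$.

Let $\Tr$ be the trace of the core. Let $h$ be the density of the dual weight of $\varphi$, which is affiliated with $L(\Real)$. Let $\cT:c(\tilde M)_+\to\tilde M_+^{\mathrm{ext}}$ be the canonical operator valued weight. For $l>0$ put
$$q=1_{[e^{-l},e^l]}(h),\qquad g=(2l)^{-1/2}q.$$
Then $\Tr(q)<\infty$ and $\cT(g^2)=1$. Let $P\subseteq\tilde P\subseteq\hat P$ be the corners of the three cores by $q$.

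By \cite{U1}, $c(\hat M)=c(\tilde M)*_{L(\Real)}c(W)$. So the bimodule $L^2(c(\hat M))\ominus L^2(c(\tilde M))$ has the form $L^2(c(\tilde M))\otimes_{L(\Real)}\mathcal K\otimes_{L(\Real)}L^2(c(\tilde M))$. As $L(\Real)$ is abelian, it is weakly contained in the coarse bimodule. Hence $P\subseteq\tilde P\subseteq\hat P$ is a Gaussian triple.

On $M$, the map $G(a)=\cT(gag)$ is the average of $\sigma_t^\varphi(a)$ against the Fej\'er kernel $\sin^2(lt)/(\pi lt^2)$. Since $R$ is a norm limit of normal finite rank maps, $\|R\circ G-R\|\to0$ as $l\to\infty$. So it suffices to prove \eqref{goal} with $R\circ G$ in place of $R$, for a fixed $l$.

\emph{Step 2: passage to the core.} An element $\zeta\in L^2(\tilde M)$ is a measurable operator affiliated with $c(\tilde M)$, and (\cite{Te})
\begin{equation}\label{haag}
\Tr(\zeta^*y\zeta)=\tr(\cT(y)\zeta\zeta^*)\quad(y\geq0),\qquad\Tr\big(1_{(s,\infty)}(\zeta^*\zeta)\big)=\|\zeta\|^2/s.
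\end{equation}
Regard $L^2(M)$ as a subspace of $L^2(\tilde M)$, and let tildes denote images under $\beta^{-1}$. Put $\psi=g\tilde e_n\tilde\xi$. By \eqref{haag}, $\psi\in qL^2(c(\tilde M))$, $\|\psi\|_2\leq1$, and
\begin{equation}\label{transfer}
\Tr(qaq\,\psi\tilde c\psi^*)=\tr\big(R(G(a))e_n\xi c\xi^*e_n^*\big),\qquad a,c\in M.
\end{equation}
In the same way, $y=\Ex_P(\psi\psi^*)$ is the density of the functional
$$P\ni b\mapsto\tr\big(R(\cT(gbg))e_n\xi\xi^*e_n^*\big).$$
The preadjoint of $R$ is compact. So, as $n$ and $\xi$ vary, $y$ stays in a compact subset of $L^1(P)$. Hence, with $p=1_{[0,C]}(y)$, the norm $\|\psi-p\psi\|_2$ is uniformly small if $C$ is large. Fix such a $C$, and let $\delta$ be given by Proposition \ref{small} for $qa_1q,\dots,qa_kq$, $C$ and $\eps/2$.

Let $p'=1_{(1/\delta,\infty)}(\tilde\xi^*\tilde\xi)$. By \eqref{haag}, $\Tr(p')=\delta$. Moreover,
$$\|\psi(1-p')\|_2^2\leq\delta^{-1}\Tr(g\tilde e_n\tilde e_n^*g)=\delta^{-1}\Tr(g^2)\varphi(e_ne_n^*)\longrightarrow0.$$
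So for large $n$, the vector $\psi'=p\psi p'$ is close to $\psi$, uniformly in $\xi$. Its support has trace at most $\delta$, and $\Ex_P(\psi'\psi'^*)\leq C$. Write $\psi'=|\psi'^*|v$ in polar form. Apply Proposition \ref{small} to $|\psi'^*|\in L^2(\tilde P)$ and the contractions $v\tilde c_jv^*\in\tilde P$. Compressions do not increase the minimal norm, so \eqref{transfer} gives \eqref{goal}.
\end{proof}

The maps $R$ approximate the identity only strongly on each letter. The next lemma will take care of the error. Write $\Ex_i=\Ex_{M_i}$.

\begin{lem}\label{letter}
Let $y$ be a reduced word whose first and last letters are not from $M_i$. For contractions $f,f'\in M_i$,
$$\|f^*yf'\|\leq\|y\|\big(\|f^*\|_\varphi+\|f'^*\|_\varphi\big).$$
\end{lem}

\begin{proof}
In the free product Hilbert space, let $\Pi$ be the projection onto the words which begin with the index $i$. Then $\Pi y\Pi=0$ and $\|(1-\Pi)f\|=\|f^*\|_\varphi$, and likewise for $f'$.
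\end{proof}

\begin{thm}\label{structure}
The pair $(A,M)$ is in $\cS$.
\end{thm}

\begin{proof}
For (S2), use \eqref{series} with the maps of Lemma \ref{cpap} and $r\to1$. The resulting maps converge to the identity on $A$. As they preserve $\varphi$, they converge strong* on $M$.

For (S1), let $e\in\cJ_M$. Take maps $R^{(k)}=*_iR_i^{(k)}$ as in \eqref{R}, with $R_i^{(k)}\to\id_{M_i}$. The ideal $I_A$ is separable. So by Lemmas \ref{core} and \ref{nuc}(2), if $k(n)\to\infty$ slowly enough, the map $\sigma=(R^{(k(n))}|_A):A\to M_\infty$ satisfies $e\in\cN(\sigma)$.

Let $\mathcal D\subseteq M_\infty$ be generated by the algebras $\cE_{M_i}$, and let $L$ be the ideal of $\mathcal D$ generated by the $\cJ_{M_i}$. Evaluating on reduced words shows that $\sigma(A)\subseteq\mathcal D$ and that $\sigma(a)-a\in L$ for $a\in A$. By Lemma \ref{nuc}(3), it remains to show that $L\subseteq\cN(\sigma')$ when $\sigma'$ is $\sigma$ or the inclusion. Since $\cN(\sigma')$ is a closed right ideal, it suffices to consider $wf$ with $w\in\mathcal D$ and $f\in\cJ_{M_i}$.

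The algebra $\mathcal D$ is densely spanned by $\cE_{M_i}$ and the elements $byb'$, where $b,b'\in\cE_{M_i}$ and $y$ is a sequence of words as in Lemma \ref{letter}. As $b^*f$ and $b'f$ are in $\cJ_{M_i}$, that lemma gives $f^*byb'f=0$. Hence $f^*zf=f^*\Ex_i(z)f$ for all $z\in\mathcal D$, where $\Ex_i$ acts on each coordinate. In particular,
$$f^*w^*\sigma'(a)wf=f^*\Ex_i(w^*\sigma'(a)w)f.$$
This map factors through a c.p.\ map from $A$ to the injective algebra $\ell^\infty(M_i)$. Since $A$ is exact, it is nuclear.
\end{proof}

\section{Classification of purely infinite free products}\label{sec-lift}

Until Theorem \ref{abstract} has been proved, $(A,M)$ and $(B,M)$ are in $\cS$, with the same $M$. Both $A$ and $B$ are simple, purely infinite, and KK-equivalent to separable nuclear C*-algebras.

For non-separable $D$, the group $\KK(A,D)$ is the inductive limit over the separable subalgebras of $D$. The last assumption implies that $\KK(A,\cdot)$ has natural six-term exact sequences for all extensions, and that it agrees with $\KK_{\mathrm{nuc}}(A,\cdot)$ (\cite{Sk}).

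\subsection{A stable uniqueness theorem}

We recall the results that we need. An extension with stable ideal $J_0$ is \emph{purely large} if, for each element $c$ outside $J_0$, the algebra $\overline{cJ_0c^*}$ contains a stable subalgebra which is full in $J_0$. A c.p.\ map $\sigma:A\to\mathcal M(J_0)$ is \emph{weakly nuclear} if $e^*\sigma(\cdot)e:A\to J_0$ is nuclear for each $e\in J_0$.

\begin{thm}\label{KK}
Let $0\to J_0\to D\to A\to0$ be an essential extension, with $J_0$ separable and stable, whose forced unitization is purely large.
\begin{enumerate}
\item If it has a weakly nuclear c.p.c.\ splitting and its class in $\KK^1(A,J_0)$ is zero, then it has a splitting which is a weakly nuclear homomorphism.
\item If $\psi$ is such a homomorphism, then each element of $\KK(A,J_0)$ is the class $[\phi,\psi]$ of a Cuntz pair, where $\phi$ is another such homomorphism.
\item If $\phi$ and $\psi$ are two such homomorphisms and $[\phi,\psi]=0$, then they are approximately unitarily equivalent through unitaries in $1+J_0$.
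\end{enumerate}
\end{thm}

Indeed, by \cite{EK} and \cite{Ga}, the extension and its homomorphic splittings are nuclearly absorbing. Then (1) follows from $\mathrm{Ext}_{\mathrm{nuc}}(A,J_0)\cong\KK^1_{\mathrm{nuc}}(A,J_0)$, as in \cite{Sc1}. Part (2) is the realization of $\KK_{\mathrm{nuc}}$ by Cuntz pairs with a given absorbing second entry (Section 2 of \cite{Sc2}). Part (3) is Theorem C of \cite{Sz} for the trivial group and weakly nuclear representations.

Put $\cE=\mathrm M_2(\cE_B)$ and $\cJ=\mathrm M_2(\cJ_B)$. Admissibility of maps into $\cE$ refers to $\mathrm M_2(M)$.

\begin{lem}\label{iso}
One has $\KK^*(A,M)=0$. The inclusions induce isomorphisms
$$\KK(A,\cJ_B)\cong\KK(A,\cE_B)\cong\KK(A,B_\infty).$$
The same holds with $\Comp$ in place of $A$.
\end{lem}

\begin{proof}
As $M$ is properly infinite, it has an infinite repeat endomorphism $\mu$, and $\id\oplus\mu$ is unitarily equivalent to $\mu$. Hence $\KK^*(A,M)=0$, and \eqref{ext} gives the first isomorphism. Among $n$ isometries of $B$ with orthogonal ranges, one satisfies $\varphi(vv^*)\leq1/n$. So there is an isometry $v\in B_\infty$ with $vv^*\in\cJ_B$. For each separable $D\subseteq B_\infty$ containing $v$, the subalgebra $D\cap\cJ_B$ is full and hereditary in $D$. Therefore $\KK(A,\cJ_B)\cong\KK(A,B_\infty)$.
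\end{proof}

\begin{lem}\label{compare}
Let $c\in\cE_+$, $e\in\cJ_+$ and $0<r<\|\lim c\|$. There is $x\in\cJ$ such that $x^*x=e$, $ex=0$, and $g(c)x=x$ for every continuous function $g$ equal to $1$ on $[r,\infty)$.
\end{lem}

\begin{proof}
By $(*)$, there is a positive contraction $f\in\cJ$ which commutes with $c$ and satisfies $fe=e$. Put $c'=(1-f)(c-r)_+$. Its limit is non-zero. So, for some $t>0$, a positive lift satisfies $\|c_n'\|>t$ for all large $n$. The hereditary subalgebra of $\mathrm M_2(B)$ generated by $(c_n'-t)_+$ contains the ranges of $n$ isometries with orthogonal ranges. Choose one of them, $v_n$, with $(\varphi\otimes\tr)(v_nv_n^*)\leq1/n$. Then $x=(v_n)e^{1/2}$ has the required properties.
\end{proof}

\begin{lem}\label{separable}
Given a separable subset of $\cE$ and finitely many admissible maps $A\to\cE$, there is a separable unital C*-algebra $\cE_0\subseteq\cE$ containing the subset and the ranges of the maps, such that, with $J_0=\cE_0\cap\cJ$,
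\begin{enumerate}
\item $\overline{cJ_0c^*}$ is stable and full in $J_0$ for every $c\in\cE_0\setminus J_0$, and
\item the given maps are weakly nuclear as maps into $\mathcal M(J_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Construct an increasing sequence of separable unital algebras $\cE_k\subseteq\cE$, starting from the given data. Choose countable dense subsets of $(\cE_k)_+$ and $(\cE_k\cap\cJ)_+$. To form $\cE_{k+1}$, adjoin the elements $x$ of Lemma \ref{compare} for $c$ and $e$ in these sets and rational $r$. Adjoin also the ranges of countably many matrix approximations of the maps $e^*\sigma(\cdot)e:A\to\cJ$, for these $e$ and the given $\sigma$ (Lemma \ref{range}). Let $\cE_0$ be the closure of the union. Then (2) holds.

For (1), we may assume that $c\geq0$. Fix $g$ with $g(0)=0$ and $g=1$ on $[r,\infty)$, where $r$ is rational and $0<r<\|\lim c\|$. For each positive $b\in J_0$, there is $x\in J_0$ for which $x^*x-b$, $bx$ and $g(c)x-x$ are as small as we wish. So $b$ is in the ideal generated by $\overline{cJ_0c}$, which is therefore full. If $b\in\overline{cJ_0c}$, then $x$ is close to this subalgebra. The criterion of Hjelmborg and R\o rdam (Theorem 2.1 and Proposition 2.2 of \cite{HR}) now shows that the subalgebra is stable.
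\end{proof}

\subsection{Existence and uniqueness of lifts}

\begin{lem}\label{cplift}
There is an admissible c.p.c.\ map $\sigma':A\to\cE_B$ with $\lim\sigma'(a)=a$ for all $a\in A$.
\end{lem}

\begin{proof}
Let $T_n:M\to B$ be as in (S2), and put $\sigma_n=T_n|_A$ and $\sigma=(\sigma_n)$. By $(*)$, there is a positive contraction $f\in\cJ_M$ with $(1-f)(\sigma(a)-a)=0$ for all $a\in A$. By (S1) for $A$, one has $(1-f)e\in\cN(\sigma)$ for all $e\in\cJ_M$.

If $x\in I_A$, then $\hat\sigma_n(x)\in I_B$. So, by (S1) for $B$ and Lemma \ref{nuc}(2), for fixed $n$ the norm $\|y^*\hat\sigma_n(x)y\|$ tends to $0$ as a contraction $y\in M$ tends to $0$ strong*. By Kaplansky's theorem and the separability of $I_A$, there is therefore a positive contraction $f'\in\cJ_B$ with $f-f'\in\cN(\sigma)$. Then
$$(1-f')e=(1-f)e+(f-f')e\in\cN(\sigma),\qquad e\in\cJ_M.$$
Take $\sigma'=(1-f')\sigma(\cdot)(1-f')$.
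\end{proof}

By a \emph{lift} we mean an admissible unital homomorphism $\phi:A\to\cE_B$ with $\lim\phi(a)=a$ for all $a\in A$.

\begin{thm}\label{lifts}
Each class in $\KK(A,B_\infty)$ which takes $[1]$ to $[1]$ is the class of a lift. Two lifts with the same class are approximately unitarily equivalent in $B_\infty$.
\end{thm}

\begin{proof}
Take $\sigma'$ from Lemma \ref{cplift}, and apply Lemma \ref{separable} to $\sigma'\oplus0:A\to\cE$. Then $D=(\sigma'\oplus0)(A)+J_0$ is an essential extension of $A$ by $J_0$. Its forced unitization $D+\Comp1\subseteq\cE_0$ is purely large. Its class is the boundary of the class of $A\to\cE_0/J_0$, and this vanishes for large enough $\cE_0$ because $\KK(A,M)=0$. Theorem \ref{KK}(1) gives a homomorphism $\psi:A\to\cE$ which lifts $a\mapsto a\oplus0$. By Lemma \ref{nuc}(3) with $L=J_0$, it is admissible.

By Lemma \ref{iso}, the difference of the prescribed class and $[\psi]$ comes from $\KK(A,\cJ)$. Enlarge $\cE_0$ so that it comes from $\KK(A,J_0)$. Theorem \ref{KK}(2) gives $\phi:A\to\cE$ with the prescribed class, which is admissible for the same reason.

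It remains to make $\phi$ unital. The projections $\phi(1)$ and $1\oplus0$ are properly infinite and have the same class in $\mathrm K_0(\cE)$. They are full, because the ideal generated by either contains $\cJ$ (Lemma \ref{compare}). By \cite{Cu}, there is $w\in\cE$ with $w^*w=1\oplus0$ and $ww^*=\phi(1)$. Its limit is a unitary of $M$, and this lifts to a unitary of $\cE_B$. So we may assume that $\lim w=1\oplus0$. Then $w^*\phi(\cdot)w$ is the required lift.

Now let $\phi$ and $\psi$ be lifts with the same class. By Lemma \ref{iso}, $[\phi\oplus0,\psi\oplus0]=0$ in $\KK(A,J_0)$ for a large enough $\cE_0$ as in Lemma \ref{separable}. By Theorem \ref{KK}(3), $\phi\oplus0$ and $\psi\oplus0$ are approximately unitarily equivalent. The unitaries almost commute with $1\oplus0$, so they can be cut down to that corner.
\end{proof}

\begin{cor}\label{descent}
Let $\kappa\in\KK(A,B)$ take $[1]$ to $[1]$. There are a unital homomorphism $\alpha:A\to B$ with $\iota_*[\alpha]=\iota_*\kappa$, and unitary conjugates $\alpha_n$ of $\alpha$, such that $(\alpha_n)$ is a lift.
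\end{cor}

\begin{proof}
Let $\phi=(\phi_n)$ be a lift of class $\iota_*\kappa$. Passing to a subsequence is an endomorphism of $M_\infty$ which fixes the constants and maps $\cJ_M$ onto $\cJ_M$. So every subsequence of $\phi$ is a lift of class $\iota_*\kappa$. By Theorem \ref{lifts}, any two subsequences are approximately unitarily equivalent.

It follows that, for a finite set $\mathcal F\subset A$ and $\eps>0$, the maps $\phi_m$ and $\phi_n$ are unitarily equivalent to within $\eps$ on $\mathcal F$ for all large $m,n$. Hence a subsequence of $\phi$ can be conjugated by a unitary of $B_\infty$ so as to be Cauchy on a dense subset of $A$. The conjugated map is then $\iota\circ\alpha$ for a homomorphism $\alpha:A\to B$.
\end{proof}

\begin{lem}\label{compose}
Let $\alpha_n:A\to B$ and $\beta_n:B\to A$ be homomorphisms such that $(\alpha_n)$ and $(\beta_n)$ are lifts. Then $\gamma=(\beta_{m(n)}\alpha_n):A\to A_\infty$ is a lift for a suitable sequence $m(n)$.
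\end{lem}

\begin{proof}
By $(*)$, there is a positive contraction $f=(f_m)\in\cJ_M$ such that $\|(1-f_m)(\beta_m(b)-b)\|\to0$ for all $b\in B$. Fix $n$, $a\in A$ and $x\in I_A$. As $m\to\infty$, one has $\beta_m\alpha_n(a)\to\alpha_n(a)$ strong*, and
$$\|(1-f_m)(\beta_m\alpha_n(a)-\alpha_n(a))\|\to0,\qquad\|f_m\hat\beta_m(\hat\alpha_n(x))f_m\|\to0.$$
So, if $m(n)$ grows fast enough, then $\lim\gamma(a)=a$ for all $a$, and $f'=(f_{m(n)})$ satisfies $f'\in\cN(\gamma)$ and $(1-f')(\gamma(a)-(\alpha_n(a))_n)=0$. For $e\in\cJ_M$, both $f'e$ and $(1-f')e$ are then in $\cN(\gamma)$.
\end{proof}

\subsection{Classification theorem}

\begin{thm}\label{abstract}
Let $(A,M),(B,M)\in\cS$, where $A$ and $B$ are simple, purely infinite, and KK-equivalent to separable nuclear C*-algebras. If $\kappa\in\KK(A,B)$ is invertible and takes $[1]$ to $[1]$, then there is an isomorphism $A\to B$ which agrees with $\kappa$ on K-theory.
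\end{thm}

\begin{proof}
Apply Corollary \ref{descent} to $\kappa$ and $\kappa^{-1}$, and obtain $\alpha:A\to B$ and $\beta:B\to A$. Since $\iota\circ\beta=\beta_\infty\circ\iota$, one has, in the order of composition,
$$\iota_*[\beta\alpha]=(\beta_\infty)_*\iota_*[\alpha]=(\beta_\infty)_*\iota_*\kappa=\iota_*[\beta]\circ\kappa=\iota_*\kappa^{-1}\circ\kappa=[\iota].$$
By Lemma \ref{compose}, $\iota\circ\beta\alpha$ is unitarily equivalent in $A_\infty$ to a lift. By (S1), $\iota:A\to A_\infty$ is also a lift. So $\beta\alpha$ is approximately unitarily equivalent to $\id_A$, by Theorem \ref{lifts}. In the same way, $\alpha\beta$ is approximately unitarily equivalent to $\id_B$.

By Elliott's intertwining argument (Corollary 2.3.4 of \cite{Ro}), $\alpha$ is approximately unitarily equivalent to an isomorphism. Since $\iota$ is injective on K-theory, $\alpha$ and $\kappa$ agree on K-theory.
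\end{proof}

\begin{thm}\label{main}
Let $A$ and $B$ be reduced free products of at least two, and at most countably many, unital separable nuclear C*-algebras other than $\Comp$, with respect to almost periodic states. Suppose that both are simple and purely infinite. Then $A\cong B$ if and only if $M_A\cong M_B$ and there is a KK-equivalence from $A$ to $B$ which takes $[1_A]$ to $[1_B]$.
\end{thm}

\begin{proof}
By Theorem \ref{structure}, $(A,M_A)$ and $(B,M_B)$ are in $\cS$. By Ueda's theorem (\cite{U2}), $M_A$ is the direct sum of a finite dimensional algebra and a full diffuse factor. The first summand vanishes because $A$ is simple and infinite dimensional. So $M_A$, and likewise $M_B$, is a non-injective factor. Proposition \ref{invariant} shows that the conditions are necessary.

The separable C*-algebras which are KK-equivalent to nuclear ones form a class closed under suspensions, mapping cones and countable direct sums. The suspension of a reduced free product $A_1*A_2$ is KK-equivalent to the mapping cone of $\Comp\to A_1\oplus A_2$ (\cite{FG}). So finite free products of nuclear algebras are in this class. A countable free product has compatible conditional expectations onto its finite subproducts. It is therefore KK-equivalent to their homotopy colimit (Section 2.4 of \cite{MN}), and is in the class as well. Identify $M_A$ with $M_B$, and apply Theorem \ref{abstract}.
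\end{proof}

To apply the theorem, we need a criterion for pure infiniteness. The following one is in the spirit of \cite{DR}.

\begin{lem}\label{pi}
Suppose that $A_1$ contains isometries $v_k$ with $\varphi_1(v_kv_k^*)\to0$, and that $A_2$ contains a Haar unitary $u$ in the centralizer of $\varphi_2$. Then $A=*_iA_i$ is simple and purely infinite.
\end{lem}

\begin{proof}
We claim that $\Ex_1(u^{-m}au^m)\to\varphi(a)1$ in norm for $a\in A$. For $a\in A_2$ there is equality. For $a=byb'$, with $b,b'\in A_2$ and $y$ a reduced word which begins and ends outside $A_2$, one has
$$\Ex_1(u^{-m}au^m)=\varphi(u^{-m}b)\,\Ex_1(y)\,\varphi(b'u^m)\to0.$$
This proves the claim. By Lemma \ref{letter}, $\|v_k^*(a-\Ex_1(a))v_k\|\to0$ for all $a\in A$. So, for each $a$, the element $x^*ax$ is close to $\varphi(a)1$ for a suitable $x=u^mv_k$. The state $\varphi$ is faithful, and the lemma follows.
\end{proof}

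For an almost periodic representation $U$, let $\Lambda(U)\subseteq\Real_+^*$ be the group generated by the eigenvalues of its analytic generator. By \cite{Sh1}, when $\Lambda(U)\neq\{1\}$ the factor $\Gamma(H,U)''$ depends only on $\Lambda=\Lambda(U)$. It is denoted by $T_\Lambda$, and it determines $\Lambda$.

\begin{cor}\label{AW}
Let $U$ and $V$ be non-trivial almost periodic orthogonal representations of $\Real$ on separable real Hilbert spaces $H$ and $K$. Then $\Gamma(H,U)\cong\Gamma(K,V)$ if and only if $\Lambda(U)=\Lambda(V)$.
\end{cor}

\begin{proof}
The algebra $\Gamma(H,U)$ is a reduced free product of copies of $\mathrm C([-2,2])$ and of at least one algebra $\mathrm C^*(w)$, where $w=\ell(h)+\sqrt\lambda\,\ell(h')^*$ and $\lambda<1$. Consider the polar decomposition $w=vb$. By \cite{Sh1}, $v$ and $b$ are $*$-free, $v$ is an isometry with $\varphi(v^kv^{*l})=\delta_{kl}\lambda^k$, and the law of $b$ has no atoms. The spectrum of $b$ is $[1-\sqrt\lambda,1+\sqrt\lambda]$, so $v\in\mathrm C^*(w)$.

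Thus $\Gamma(H,U)$ is a free product of Toeplitz algebras and interval algebras, with almost periodic states. By Lemma \ref{pi}, it is simple and purely infinite. The unital inclusion of $\Comp$ into each free factor is a KK-equivalence. By the description of the KK-type in the proof of Theorem \ref{main}, so is $\Comp\to\Gamma(H,U)$. Apply Theorem \ref{main}.
\end{proof}

\begin{cor}
Simple purely infinite reduced free products of two finite dimensional C*-algebras, with respect to faithful states, are classified by $(\mathrm K_0,[1],\mathrm K_1,\Lambda)$, where $\Lambda$ is the group generated by the modular eigenvalues of the two states.
\end{cor}

\begin{proof}
The algebra satisfies the UCT, by \cite{FG}. Its weak closure is $T_\Lambda$, by the theorem of Hartglass and Nelson \cite{HN}, since there is no finite dimensional summand.
\end{proof}

\begin{rem}
The two invariants are independent. Let $D$ be a unital Kirchberg algebra, let $\Lambda=\Lambda(U)\neq\{1\}$, and choose $\lambda<1$ in $\Lambda$. Give $D$ the state whose density matrix, in an irreducible representation, has the eigenvalues $(1-\lambda)\lambda^k$, $k\geq0$. By Lemma \ref{pi}, the free product $D*\mathrm C([0,1])*\Gamma(H,U)$ falls under Theorem \ref{main}. It is unitally KK-equivalent to $D$. By the polar decomposition above, its weak closure is $T_\Lambda$.
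\end{rem}

\begin{rem}
Almost periodicity enters only through Section \ref{sec-model}. We do not know whether Theorem \ref{main} holds for states with continuous modular spectrum.
\end{rem}

\end{document}
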